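# Chaos in the Mackey–Glass, Lasota and Nicholson equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass equation for blood cell regulation has a hyperbolic horseshoe for every Hill exponent $n\ge4$, on an unbounded open set of the remaining parameters. We also prove that Lasota's red blood cell equation, including Nicholson's equation, has a topological horseshoe. The nonlinearities are the original ones, and the proofs use no computer.

## 1. Introduction

Where do large, irregular fluctuations of blood cell counts come from? Bonnet and Méléard [1] showed that an unregulated amplification cascade magnifies stem cell noise. Their relative fluctuations still vanish as the number of stem cells grows, as do the Gaussian fluctuations in the regulated model of [2].

In 1977 Mackey and Glass [3] and Lasota [4] proposed that delayed regulation produces irregular fluctuations without any noise. After rescaling, their models are

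$$x'(t)=-x(t)+\mu f(x(t-\tau)),\tag{1}$$

with $f(x)=x/(1+x^n)$ and $f(x)=x^\beta e^{-x}$ respectively. The case $\beta=1$ is Nicholson's blowflies equation [5]. These equations became standard numerical examples of chaos [6].

**Previous results.** Chaos has been proved for nonlinearities close to step functions by an der Heiden and Walther [7]. It has also been proved for specially constructed nonlinearities by Lani-Wayda and Walther [8] and Lani-Wayda [9].

For the Mackey–Glass equation itself, there are rigorous results on periodic and connecting orbits [10, 11, 12] and numerical computations of transverse homoclinic orbits [13]. Walther [14] calls a proof of chaos "a challenge which calls for new ideas". The problem is recorded as open in [15], and in [11] for both $x/(1+x^n)$ and $xe^{-x}$. Lasota conjectured that his equation has a nontrivial ergodic invariant measure for suitable parameters; see [16] for numerical evidence.

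**New results.** We prove chaos when the amplification $\mu$ is large. The phase space consists of positive continuous functions on an interval of length $\tau$. Our Poincaré sections prescribe the value $1$ at one point of that interval.

**Theorem A (Mackey–Glass).** Let $f(x)=x/(1+x^n)$ with real $n\ge4$, and let $\mathcal J$ be a compact subset of

$$\Big[1+\frac2{n-1},\ 2-\frac1{(n-1)^2}\Big).$$

For all sufficiently large $\mu$ and all $\tau$ with $\tau/\log\mu\in\mathcal J$, equation (1) has a Poincaré map $Q$ with a compact invariant set $\Lambda$ such that:

1. $Q|_\Lambda$ is topologically conjugate to the shift on $\{1,2\}^{\mathbb Z}$;
2. $\Lambda$ is uniformly hyperbolic, with one unstable direction.

In particular, there are infinitely many hyperbolic periodic orbits and transverse homoclinic orbits.

The choice $\tau=\frac74\log\mu$ works for every $n\ge4$, including the classical exponents $9.65$ and $10$.

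**Theorem B (Lasota, Nicholson).** Let $f(x)=x^\beta e^{-x}$ with $\beta\ge1$, and let $\mathcal J\subset(1,2)$ be compact. For all sufficiently large $\mu$ and all $\tau$ with $\tau/\log\mu\in\mathcal J$, equation (1) has a Poincaré map $Q$ with a compact invariant set $\Lambda$ such that the shift on $\{1,2\}^{\mathbb N}$ is a topological factor of $Q|_\Lambda$.

**Corollary C.** In both cases, the semiflow has a compact invariant set of topological entropy at least $\frac1{3\tau}\log\frac{1+\sqrt5}2$. It therefore has an ergodic invariant probability measure of positive entropy. In particular, Lasota's conjecture holds for every $\beta\ge1$.

We do not treat the value $\mu=2$ used in the classical simulations, and we do not claim that $\Lambda$ is an attractor.

**Mechanism.** On a logarithmic scale, a large and almost periodic oscillation acts as a clock. Each trough contains a secondary peak, which we call the *ripple*. The size of the ripple evolves by an expanding map with two branches.

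Large-parameter reductions of delay equations have a long history, notably in work of Kashchenko, of Kolesov, Mishchenko and Rozov, and of Mallet-Paret and Nussbaum, who used max-plus limits. We also use the standard ideas of shadowing [17] and of stretching along paths, the latter due to Kennedy and Yorke and to Papini and Zanolin.

Throughout, $L=\log\mu$ and $T=\tau/L$. All estimates are uniform for $T\in\mathcal J$.

## 2. The max-plus limit of the Mackey–Glass equation

Put $m=n-1\ge3$, $q=T+1$, and

$$X(t)=x(Lt),\quad z=\frac{\log X}L,\quad w(t)=z(t)+t,\quad E=e^{Lw},\quad h=\frac1{1+X^n}.$$

Equation (1) becomes

$$E'(t+T)=Le^{Lq}E(t)h(t).\tag{2}$$

In particular, $w$ increases along solutions. The limit equation is

$$w(t+T)=\max\Big\{w(t_0+T),\ q+\max_{[t_0,t]}G\Big\},\qquad G(s)=s+\min\{z(s),-mz(s)\}.\tag{3}$$

It is solved uniquely by the method of steps. Define

$$r=1+\tfrac1m,\quad \sigma=T-1-\tfrac2m,\quad S=\sigma+1,\quad p=\sigma+r=T-\tfrac1m,\quad \Pi=p+q.$$

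The hypothesis of Theorem A reads

$$0\le\sigma<1-2/m-1/m^2.\tag{4}$$

Initial data are given on the *window* $[-2/m,S]$, which has length $T$. We write $\|\cdot\|$ for the supremum norm on the window.

**Lemma 1.** Let $z^*$ be a Lipschitz solution of (3), and let $z$ solve (2) with $\|z-z^*\|\le\eta$. Then $|z-z^*|\le C(\eta+L^{-1}\log L)$ on every fixed bounded forward interval.

*Proof.* Integrating (2) gives

$$w(t+T)=\frac1L\log\Big(e^{Lw(t_0+T)}+L\int_{t_0}^te^{L(q+G(s))+O(1)}\,ds\Big).$$

On the first delay interval, replacing $z$ by $z^*$ changes the right side by at most $m\eta+O(1/L)$. For $z^*$, the right side differs from the maximum in (3) by $O(L^{-1}\log L)$. The upper bound is immediate. For the lower bound, keep either the first term or the integral over an interval of length $1/L$ containing a maximum point of $G$. If $t-t_0<1/L$, the first term suffices. Now iterate. ∎

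For $0<a\le1/(m-1)$ and $0<b<1$, set $\alpha=\sigma+ra$, $v=\sigma+rb$, and

$$\Phi_{a,b}(t)=\max\big\{-t,\ \min\{m(t-\alpha),\,v-t\},\ m(t-p)\big\},\qquad -2/m\le t\le T.$$

This function has successive slopes $-1,m,-1,m$. Its corners are:

| Corner | Time | Height |
|---|---|---|
| first minimum | $t_1=\alpha/r$ | $-\alpha/r$ |
| top of the ripple | $t_2=\sigma+a+b/m$ | $b-a$ |
| second minimum | $t_3=S+b/m$ | $b-1$ |

We have $0<t_1<t_2<S<t_3<p$.

**Lemma 2 (one cycle).** Let $z$ solve (3) with initial data $\Phi_{a,b}$. Put

$$b^{\rm I}=1-(m-1)b,\qquad b^{\rm II}=mb-(m-1)(1+a).$$

Then $z=\Phi_{a,b}$ on $[-2/m,T]$. Moreover, $z(\Pi+\cdot)=\Phi_{a',b'}$ on that interval in the following cases.

- **(I)** If $b^{\rm I}>0$, then $(a',b')=(b,b^{\rm I})$.
- **(II)** If $b>a$ and $b^{\rm II}>\max\{0,b^{\rm I}\}$, then $(a',b')=(a,b^{\rm II})$.

*Proof.* On $[-2/m,0]$ we have $G(s)=ns$. Thus (3) gives $z(t)=\max\{v-t,m(t-p)\}$ on $[S,T]$, which is the first claim.

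For $0\le t\le T$, equation (3) gives $\Psi(t):=z(T+t)=1-t+\max_{[0,t]}G$. Here $w$ is nondecreasing and $G\le w$, with equality where $\Phi_{a,b}\le0$. Hence

$$\Psi(t)=\begin{cases}1+\Phi_{a,b}(t)&\text{where }\Phi_{a,b}(t)\le0,\\ 1+\max\{\alpha-t,\ m(t-v)\}&\text{on }[\alpha,v],\text{ if }a<b,\\ 1+p-t&\text{on }[p,T].\end{cases}$$

The interior local minima of $\Psi$ are at $t_1$, at $t_3$ and, if $a<b$, at $t_4=(\alpha+mv)/n\in(t_2,v)$. Their heights are $1-\alpha/r$, $b$ and $1-(b-a)$. All are positive, because (4) and $r/(m-1)\le2/m$ give $\alpha<1-m^{-2}$.

As long as $\Psi\ge0$, a second application of (3) gives

$$z(\Pi+t')=-t'+\max\Big\{0,\max_{[0,t]}H\Big\},\qquad H(s)=s+\tfrac1m-m\Psi(s),\tag{5}$$

where $t'=t-1+1/m$, so that $\Pi+t'=2T+t$.

The function $H$ increases where $\Psi$ decreases, and decreases where $\Psi$ increases. Its local maxima are

$$H(t_1)=m(\alpha-1+m^{-2})<0,\qquad H(t_4)=\sigma+rb^{\rm II},\qquad H(t_3)=\sigma+rb^{\rm I}.$$

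On a decreasing piece $\Psi(t)=1+c-t$, we have

$$-t'+H(t)=m(t'-c).\tag{6}$$

The piece ending at $t_4$ has $c=\alpha$, and the piece ending at $t_3$ has $c=v$.

In case (I), $H(t_3)>0$ and $b<1/(m-1)$. If $t_4$ is present, then

$$H(t_4)<\sigma+\frac{rm}{m-1}-r(m-1)\le\sigma+2-m+\frac1m<0.$$

So $t_3$ is the only local maximum that contributes to (5). In case (II), $H(t_4)>\max\{0,H(t_3)\}$, so only $t_4$ contributes. By (6), this produces the stated ripple in each case.

In particular, $z(\Pi+t')=-t'$ for $-1\le t'\le0$, so $\Psi(t)=1+p-t$ on all of $[p,p+1]$. Thus (5) holds up to $t'=T$. Formula (6) with $c=p$ gives the last piece of $\Phi_{a',b'}$. ∎

We record two facts from this proof. Primes refer to $\Phi_{a',b'}$.

- The function $G$ has a unique maximum on $[0,T]$, at $p$.
- The strict inequality $q+G(t-T)<w(t)$ holds on the *clock interval* $(T+p,\Pi+t_1')$ and on the *ripple tail* $(\Pi+t_2',\Pi+t_3')$.

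**Symbolic solutions.** For $\omega\in\{1,2\}^{\mathbb Z}$, the equations

$$b_k=\frac{1-b_{k+1}}{m^{\omega_k}-1}$$

have a unique solution with all $b_k\in[0,1/(m-1)]$, by contraction. It depends continuously on $\omega$ and is bounded away from zero. Moreover,

$$b_k\ge\frac1{2(m-1)}\ \text{ if }\omega_k=1,\qquad b_k\le\frac1{m^2-1}\le\frac1{4(m-1)}\ \text{ if }\omega_k=2.\tag{7}$$

Let $\Phi_k$ be the restriction of $\Phi_{b_{k-1},b_k}$ to the window. Then **equation (3) takes $\Phi_k$ to $\Phi_{k+1}$ in time $\omega_k\Pi$.**

For $\omega_k=1$, this is case (I). For $\omega_k=2$, case (I) first gives $(a,b)=(b_k,1-(m-1)b_k)$. This pair has $b\ge3/4>a$, $b^{\rm I}<0$ and $b^{\rm II}=1-(m^2-1)b_k=b_{k+1}>0$. So case (II) applies next.

By compactness, these strict inequalities are uniform in $\omega$.

## 3. The derivative of the return map

Fix $\omega$ and $k$, and put $j=\omega_k$. Let $z^*$ be the solution of (3) starting from $\Phi_k$. From now on $G,H,\Psi$ and the corner times refer to $z^*$.

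Let $z$ solve (2) with initial data $\varphi$, where $\varphi(0)=0$ and $\|\varphi-\Phi_k\|\le\eta$. In this section, $o(1)$ tends to zero uniformly as $L\to\infty$ and $\eta\to0$.

A variation $\xi$ of $z$ satisfies

$$(E\xi)(T+t)=(E\xi)(T+t_0)+\int_{t_0}^t\kappa(s)\xi(s)\,dE(T+s),\tag{8}$$

where $\kappa=Xf'(X)/f(X)\in(-m,1)$. So $\xi(T+t)$ is a weighted average of $\xi(T+t_0)$ and of values of $\kappa\xi$. Together with Lemma 1, this has three consequences.

- **Boundedness.** On bounded intervals, $|\xi|\le C\|\xi\|$.
- **Localization.** The weight has density $e^{L(q+G(s)+o(1))}$. Terms whose exponent stays strictly below the largest one contribute $o(1)$.
- **Flatness.** On compact subsets of a clock interval or a ripple tail, $E'/E$ is exponentially small in $L$. There $w$ and $\xi$ are constant, and $z'=-1$, up to exponentially small errors.

By flatness, $z$ has a unique zero $t_*$ near $j\Pi$, and this zero is simple. The return map $P_j\varphi=z(t_*+\cdot)$ is therefore $C^1$, with

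$$DP_j(\varphi)\xi=\Big(\xi-\frac{\xi(t_*)}{z'(t_*)}z'\Big)(t_*+\cdot).\tag{9}$$

On the returned window we have

$$-1\le z'\le m.\tag{10}$$

Indeed, $z'\ge-1$, and $z'$ itself solves (8). It starts near $-1$ on the clock interval. At the relevant delayed times $z^*>0$, so $\kappa<0$ and $\kappa z'\le m$. This proves (10).

Fix a small $\theta>0$, and put $I=[-2/m,0]$ and $J=[t_2+\theta,S]$. Let $D_k$ be the closed convex set of continuous $\varphi$ with $\varphi(0)=0$ for which $w(t)=\varphi(t)+t$ satisfies

$$|w|\le L^{-2}\ \text{on }I,\qquad w\le w(S)\ \text{on }[t_2-\theta,S],\qquad w\ge w(S)-L^{-2}\ \text{on }J.$$

Then $\Phi_k\in D_k$. By flatness and monotonicity of $w$, we have $P_j\varphi\in D_{k+1}$ for small $\eta$ and large $L$. Define the seminorm

$$N_k(\xi)=\max\Big\{\sup_I|\xi|,\ \sup_J|\xi-\xi(S)|\Big\}.$$

**Proposition 3.** Let $\varphi\in D_k$ with $\|\varphi-\Phi_k\|\le\eta$. Let $\xi(0)=0$, and put $\zeta=DP_j(\varphi)\xi$ and $\lambda_k=-(m^j-1)$. Then

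$$|\zeta(S)-\lambda_k\xi(S)|\le\mathcal E,\qquad \|\zeta\|\le m^3|\xi(S)|+\mathcal E,\qquad N_{k+1}(\zeta)=o(1)\|\xi\|,$$

where $\mathcal E=CN_k(\xi)+(C\theta+o(1))\|\xi\|$. The constant $C$ does not depend on $\theta$. The $o(1)$ terms are taken with $\theta$ fixed.

*Proof.* The third estimate follows from flatness and (9). For the other two, normalize $\|\xi\|=1$ and put $d=\xi(S)$. We use two notations:

- $\approx$ means equality up to $C(N_k(\xi)+\theta)+o(1)$.
- Near a point $s_0$, $\simeq$ means equality up to an $L$-dependent positive constant and a factor $1+O(|s-s_0|)+o(1)$.

We first compute two averages. In each, the weight concentrates at $s_0$, so the factors $1+O(|s-s_0|)$ change the result by $o(1)$.

**(V) A valley.** Let $s_0$ be a local minimum of $\Psi$. Suppose that near $s_0$,

$$E(T+s)=A(s)+B(s),\qquad A\simeq1,\qquad B\simeq e^{nLs}.$$

Suppose also that the relative variations of $A$ and $B$ are $\approx d_A$ and $\approx d_B$.

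Since $\Psi>0$, we have $\kappa(T+s)=-m+o(1)$. The weight $dE(2T+s)$ is asymptotically proportional to $e^{nLs}(A+B)^{-m}ds$. Replace $A$ and $B$ by their asymptotic forms and put $y=B/A$. In the limit $y$ ranges over $(0,\infty)$, and the weight is proportional to $(1+y)^{-m}dy$. The mean of $1/(1+y)$ is $(m-1)/m$. Hence the mean of $(\kappa\xi)(T+s)$ is

$$\approx-(m-1)d_A-d_B.$$

**(U) An upward crossing.** Suppose $z^*$ crosses zero upward at $s_0$, and $E\simeq e^{nLs}$ there. Then $X\simeq e^{mLs}$, and the limiting weight $dE(T+s)$ is proportional to $X^{1/m-1}f(X)\,dX$. By integration by parts, the mean of $\kappa$ tends to

$$\frac{\int_0^\infty X^{1/m}f'(X)\,dX}{\int_0^\infty X^{1/m-1}f(X)\,dX}=-\frac1m.$$

*Step 1: the rest of the trough.* On $[S,T]$, write $E=E(S)+R$. Since $E=1+o(1)$ on $I$, equation (2) gives

$$R(t)\sim n^{-1}e^{L(q+n(t-T))}$$

locally uniformly on $(S,T)$. By (8), $E\xi=dE(S)+O(N_k(\xi))R$.

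*Step 2: the clock.* We have $\xi\approx0$ near $-1/m$. Localization gives $\xi\approx0$ near $p=T-1/m$. Since $G$ has its unique maximum at $p$, localization and flatness give $\xi\approx0$ on compact subsets of the clock interval.

*Step 3: the valley at $t_3$.* Put $\bar t=\max\{t_2,v\}\le\sigma+2/3$. This is where the piece $\Psi(t)=1+v-t$ begins. By the proof of Lemma 2, there is $c_0>0$, independent of $\theta$, such that $H<0$ on $[0,\bar t+c_0]$. Assume $\theta<c_0/2$.

For $t$ in a compact subset of $[\bar t+c_0,p)$, split

$$E(T+t)=E(T)+Le^{Lq}\int_0^tEh=A(t)+B(t),\qquad B(t)=Le^{Lq}\int_S^{\max(t,S)}Rh.$$

By Step 1, $B\simeq e^{nLt}$ near $t_3$, and its relative variation is $\approx0$ wherever $B>0$.

In units of $Le^{Lq}E(S)$, the contributions to $A$ are as follows.

- The term $E(T)$ and the times $s\le\bar t-\theta$ contribute $o(1)$, because $G<v$ there.
- The times $|s-\bar t|\le\theta$ contribute at most $2\theta$, by the definition of $D_k$.
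- For $s\ge\bar t+\theta$, the integrand is $1+o(1)$ and $\kappa=1+o(1)$. The corresponding integrand in (8) is $d+O(N_k(\xi))+o(1)$.

In these units, therefore, $A(t)=t-\bar t+c+o(1)$, where $c$ does not depend on $t$ and $|c|\le\theta$. So $A\simeq1$ near each point of the range considered, and its relative variation is $\approx d$. Comparing exponents shows that $B/A\to0$ to the left of $t_3$ and $B/A\to\infty$ to its right.

*Step 4: the next ripple.* Apply (8) from time $2T$, up to any fixed time before $\Pi+t_3'$. By (5), only the clock value and the times $T+s$ with $\bar t+c_0\le s\le t_3+o(1)$ carry weight. Step 3 then gives:

- throughout this range, $|\xi|\le m|d|+\mathcal E$;
- locally on the open rising side of the new ripple, $\xi\approx-md$ and $E\simeq e^{nLt}$;
- on compact subsets of the ripple tail, $\xi\approx-(m-1)d$, by (V).

Step 2 gives $\xi(t_*)\approx0$ when $j=1$. With (9) and (10), this proves the proposition for $j=1$.

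*Step 5: the second cycle.* Let $j=2$. Shift time by $\Pi$, and let $\alpha,v,t_i,G,H$ refer to the new profile, for which $t_1<\alpha<t_2<t_4<v$. Step 2 applies again, so $\xi\approx0$ on the next clock interval.

For $s$ in a compact subset of $(\alpha,t_4)$, the maximum of $G$ on $[0,s]$ is attained only at $\alpha$. Step 4 and (U) give

$$\xi(T+s)\approx(-1/m)(-md)=d.$$

Fix $s_1\in(t_2,t_4)$, and put $A=E(T+s_1)$ and $B(s)=E(T+s)-A$. On compact subsets of $[s_1,v)$, the function $E$ is constant up to a factor $1+o(1)$. There we also have $z^*>0$ and $\xi\approx-(m-1)d$. Hence $B\simeq e^{nLs}$ near $t_4$, and its relative variation is $\approx m(m-1)d$.

By case (II) of Lemma 2, the weight for the next ripple tail concentrates at $t_4$. On that tail, (V) gives

$$\xi\approx-(m-1)d-m(m-1)d=-(m^2-1)d.$$

For the whole returned window, only the clock value and the times $T+s$ with $\alpha+c_1\le s\le t_4+o(1)$ carry weight, for some fixed $c_1>0$. Thus $|\xi|\le m^3|d|+\mathcal E$ there. Equations (9) and (10) finish the proof. ∎

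## 4. Proof of Theorem A

On functions vanishing at $0$, use the equivalent norms

$$\|\xi\|_k=\max\big\{|\xi(S)|,\ \|\xi\|/\Gamma,\ \Gamma N_k(\xi)\big\}.$$

Choose $\Gamma\ge4m^3+4$ large and put $\theta=\Gamma^{-2}$. Then choose $\eta$ small and $L$ large. For $\|\xi\|_k\le1$, Proposition 3 gives

$$|\zeta(S)-\lambda_k\xi(S)|\le\tfrac13,\qquad \|\zeta\|\le m^3+\tfrac13,\qquad \Gamma N_{k+1}(\zeta)\le\tfrac12.\tag{11}$$

Note that $|\lambda_k|\ge2$.

**One orbit for each $\omega$.** Let $\mathcal B_\omega$ be the set of sequences $(\varphi_k)$ with $\varphi_k\in D_k$ and $\|\varphi_k-\Phi_k\|_k\le\eta/\Gamma$. It is convex and complete for the norm $\sup_k\|\cdot\|_k$.

Choose continuous functions $\chi_k$ with values in $[0,1]$, equal to $0$ on $I$ and to $1$ on $[t_2-\theta,S]$. Adding a multiple of $\chi_k$ preserves $D_k$ and does not change $N_k$. Define

$$(\mathcal T\varphi)_k=P_{\omega_{k-1}}\varphi_{k-1}+c_k\chi_k,$$

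where $c_k$ is chosen so that

$$(\mathcal T\varphi)_k(S)=\varphi_k(S)+\lambda_k^{-1}\big[\varphi_{k+1}(S)-(P_{\omega_k}\varphi_k)(S)\big].$$

At a fixed point, every bracket vanishes, and hence every $c_k$ vanishes. So the fixed points are exactly the orbits $\varphi_{k+1}=P_{\omega_k}\varphi_k$ in $\mathcal B_\omega$.

By (11), the derivative of $\mathcal T$ sends a unit vector to one whose three norm components are at most

$$\frac{1+1/3}2,\qquad \frac{2(m^3+1/3)+2/3}\Gamma,\qquad \frac12.$$

Thus $\mathcal T$ is $\frac23$-Lipschitz. By Lemma 1, $\mathcal T\Phi-\Phi\to0$ as $L\to\infty$, uniformly in $\omega$. For large $L$, the map $\mathcal T$ therefore preserves $\mathcal B_\omega$ and has a unique fixed point $(\varphi_k(\omega))$.

**Conjugacy.** Uniqueness gives $\varphi_1(\omega)=\varphi_0(\mathrm{shift}\,\omega)$.

By (10), the functions $\varphi_k(\omega)$ are equicontinuous. If $\omega^i\to\omega$, every coordinatewise limit point of the corresponding orbits is an orbit in $\mathcal B_\omega$. Uniqueness shows that $\omega\mapsto\varphi_0(\omega)$ is continuous.

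Each orbit defines a solution of (1) on $\mathbb R$ with values in a compact subset of $(0,\infty)$. Such solutions are real analytic, by Nussbaum's theorem [18]. Hence $\varphi_0(\omega)$ determines the whole solution.

For small $\eta$, (7) shows that $\varphi_k$ determines $\omega_{k-1}$ and $\omega_k$. These symbols identify the preceding and following return times, and so determine $\varphi_{k\pm1}$. Thus $\omega\mapsto\varphi_0(\omega)$ is injective.

Let $\Lambda$ be its image, and set $Q=P_j$ near the part of $\Lambda$ where $\omega_0=j$. This proves assertion 1.

**Hyperbolicity.** Let $A_k=DQ(\varphi_k)$. The same contraction, applied to affine maps, shows that $\xi_{k+1}=A_k\xi_k+g_k$ has a unique bounded solution for each bounded sequence $(g_k)$. This property is equivalent to an exponential dichotomy on $\mathbb Z$ [19, Theorem 7.6.5].

Consider the cones $\mathcal C_k=\{\xi:\|\xi\|_k=|\xi(S)|\}$. By (11):

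- $A_k$ maps $\mathcal C_k$ into $\mathcal C_{k+1}$ and expands its vectors by at least $5/3$.
- If $A_k\xi\notin\mathcal C_{k+1}$, then $\|A_k\xi\|_{k+1}\le\frac12\|\xi\|_k$.

A nonzero stable vector cannot lie in a cone, so stable vectors contract by at least $1/2$. An unstable vector must lie in the cone, since otherwise its backward iterates would grow. A subspace contained in $\mathcal C_k$ has dimension at most one, and the unstable space is nonzero because some vectors grow.

The rates and the bounds on $A_k$ are independent of $\omega$. This proves assertion 2. Periodic sequences give periodic orbits. Nonconstant sequences equal to $1$ for all large $|k|$ give homoclinic orbits, which are transverse because they lie in a hyperbolic set. ∎

## 5. Proof of Theorem B

For $f(x)=x^\beta e^{-x}$, the limiting feedback has infinite slope, and logarithmic corrections matter. We therefore estimate directly in the original time, with new notation:

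$$\ell=\log L,\quad \sigma=\tau-L,\quad u=\tau-\ell,\quad t_0=\frac{L+\tau}2,\quad \Delta=L^{4/5}.$$

We have $0<\sigma<\tau/2<L<t_0<\tau$, with gaps of order $L$. The symbols $\asymp$ and $\lesssim$ hide constants independent of $L$, and $c,C$ denote such positive constants.

The function $W(t)=e^tx(t)$ satisfies

$$W'(t+\tau)=\mu e^{t+\tau}f(x(t)).\tag{12}$$

So $W$ is nondecreasing, which we use repeatedly for lower bounds.

Let $\mathcal K_\infty$ be the set of positive continuous initial data on $[-\tau/2,\tau/2]$ such that:

- $W$ is nondecreasing and $W(0)=1$;
- $\log W$ is $1/L$-Lipschitz on $[-\tau/2,0]$ and on $[\sigma+\Delta,\tau/2]$.

Put $v=\log W(\tau/2)$, and let $\mathcal K$ be the subset where $|v-\sigma|\le2\Delta$.

**Lemma 4 (a front).** Suppose $X(t)\asymp e^{b-t}$ and $-1\le X'/X\le-\frac12$ almost everywhere on $[a,b-\frac34\ell]$, where $a\le b-2\ell$. Put

$$R(t)=\mu\int_a^te^{s-t}f(X(s))\,ds.$$

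For a sufficiently large constant $C$:

1. $R$ and $R'+R$ are at most $\mu^{-10}$ on $[a,b-\ell-C]$;
2. $R(b-\ell+C)\ge\mu^{1/2}$ and $R(b-\frac34\ell)\ge\mu e^{-O(L^{3/4})}$;
3. $\int_{b-\ell-C}^{b-\ell+C}f(R(t))\,dt\asymp1/L$.

*Proof.* Since $X$ is large, the logarithmic derivative of $e^sf(X(s))$ lies between $X(s)/4$ and $X(s)$. Also $X(s)\ge X(t)$ for $s\le t$, and $X(s)\le eX(t)$ for $t-1\le s\le t$. Hence $R(t)\lesssim\mu f(X(t))/X(t)$, and the reverse bound holds for $t\ge a+1$.

Together with $R'+R=\mu f(X)$, this proves 1 and 2. It also gives $R'/R\asymp L$ on the interval in 3. Changing variables to $R$ proves 3, since $\int_0^\infty f(R)\,dR/R$ is finite and positive. ∎

Write $Y(t)=x(\tau+t)$.

**Lemma 5 (closing a cycle).** Suppose that, for some $u_*=\tau-O(\ell)$ with $u_*+C\le\tau$ and some $y_*\in[\sqrt\ell,L^2]$:

- $Y\ge\mu^c$ on $[0,t_0]\cup[u_*+C,\tau]$;
- $Y(t)\asymp y_*e^{u_*-t}$ on $[t_0,u_*-C]$;
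- $Y(\tau)=\mu e^{O(L^{3/4})}$.

Then $x$ crosses $1$ exactly once in $[2\tau,2\tau+t_0]$, transversally, at a time $t_*=2\tau+\log Y(\tau)+o(1)$. The segment $x(t_*+\cdot)$ lies in $\mathcal K_\infty$, and its coordinate $v'$ satisfies

$$e^{v'}\asymp1+\frac{\mu e^{u_*}}{Y(\tau)}M,\qquad\text{where }-\log M\asymp y_*.\tag{13}$$

*Proof.* Put $s_+=\log Y(\tau)+\tau/2+1$. By monotonicity of $W$, we have $Y\ge e^{\tau/2-1}$ on $[\tau,s_+]$, and $x(2\tau+s)\ge\mu^{-2}$ for $0\le s\le s_+$.

Therefore $(W'/W)(2\tau+s)$ is smaller than every power of $1/\mu$ for $s\in[0,t_0]\cup[u_*+C,s_+]$. This gives the crossing. It also gives membership in $\mathcal K_\infty$, because $u_*-\log Y(\tau)=\sigma+O(L^{3/4})$.

Integrating (12) gives the first part of (13), with

$$M=\int_{t_0}^{u_*+C}e^{s-u_*}f(Y(s))\,ds.$$

We have $Y\gtrsim y_*$ throughout this interval, and $Y\asymp y_*$ on $[u_*-C-1,u_*-C]$. Since $y_*\to\infty$, it follows that $-\log M\asymp y_*$. ∎

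Denote the resulting continuous return map by $P$.

**The beginning of a cycle.** Take data in $\mathcal K_\infty$ with $v\le\tau$. On $[\tau/2,\tau]$,

$$x(t)=e^{v-t}+R(t-\tau),$$

where $R$ is as in Lemma 4 with $X=x$, $a=-\tau/2$ and $b=0$. Write $C_0$ for the constant in that lemma. Then

$$x(t)\sim e^{v-t}\ \text{ and }\ x'/x\to-1\ \text{ on }[\tau/2,u-C_0],\qquad x(\tau)\asymp\mu.\tag{14}$$

The last estimate holds because $f$ is bounded and $x\asymp1$ on $[-1,0]$. Also, $x\ge\mu^{1/3}$ on $[u+C_0,\tau]$.

**The first cycle.** Take data in $\mathcal K$. Put $Z(t)=e^tY(t)$ and $y=Y(u-C_0)$. Then

$$Z(t)=x(\tau)+\mu\int_0^te^sf(x(s))\,ds.\tag{15}$$

Since $f(x)\lesssim x$, we have $y\lesssim L^2e^{v-\sigma}$. If $v=\sigma+2\Delta$, then $x\asymp1$ on $[v,v+1]$, so $y\gtrsim Le^{2\Delta}$. Thus

$$y<\sqrt\ell\ \text{ if }v=\sigma-2\Delta,\qquad y>L^2\ \text{ if }v=\sigma+2\Delta.\tag{16}$$

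Now restrict to the set $K_0\subset\mathcal K$ where $\sqrt\ell\le y\le L^2$.

On $(\tau/2,u-C_0]$, (14) shows that $Z'$ is asymptotic to the nonincreasing function $\mu e^{t+\beta(v-t)}$. Hence $0\le Z'/Z\le2/(t-\tau/2)$ there. It follows that

$$Y(t)\asymp ye^{u-t}\ \text{ and }\ Y'/Y\to-1\ \text{ on }[t_0,u-C_0].\tag{17}$$

The same bound gives $Y\gtrsim L^{-2}e^{u-t_0}$ on $[\tau/2+1,t_0]$. On $[0,\tau/2+1]$ we have $Y\gtrsim\mu e^{-\tau/2}$. So $Y\ge\mu^c$ on $[0,t_0]$.

Near $u$, the term $e^{v-t}$ is $\mu^{-1+o(1)}$. Since $f$ is Lipschitz, Lemma 4(3) gives $\int_{u-C_0}^{u+C_0}f(x)\asymp1/L$. By (15), $Z\asymp\mu e^u/L$ on $[u+C_0,\tau]$. In particular, $Y(\tau)\asymp\mu/L^2$.

Lemma 5 now applies with $u_*=u$ and $y_*=y$. It gives

$$t_*=2\tau+L-2\ell+O(1),\qquad e^{v'}\asymp1+L^2e^uM,\qquad -\log M\asymp y.\tag{18}$$

Consequently,

$$v'=u+2\ell-o(\ell)\ \text{ if }y=\sqrt\ell,\qquad v'=O(1)\ \text{ if }y=L^2.\tag{19}$$

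**The second cycle.** Suppose in addition that $|v'-u|\le\ell/2$. Then (18) forces $y\asymp\ell$.

By (17), Lemma 4 applies to $X=Y$ with $a=t_0$ and $b=u+\log y$. It describes the rising side of the new ripple. Move the time origin to $t_*$. By (18), this front occurs at

$$\alpha=\sigma+\log y+O(1).$$

The other term in $x$ is the clock $e^{-t}(1+o(1))$, which is at most $\mu^{-c}$ near $\alpha$. So for some constant $C_1$,

$$W\le2\ \text{on }[0,\alpha-C_1],\qquad \int_{\alpha-C_1}^{\alpha+C_1}f(x)\asymp\frac1L,\qquad x\ge\mu^{1/3}\ \text{on }[\alpha+C_1,\sigma+\Delta].$$

Let $Y$ and $Z$ now refer to the new origin, keeping the same number $y$. By (14) and (15),

$$Z(0)\asymp\mu,\qquad Z(\sigma+\Delta)\asymp\mu e^\alpha/L\asymp ye^u.$$

These estimates give $Y\ge\mu^c$ on $[0,t_0]$.

By (14) and the definition of $\mathcal K_\infty$, Lemma 4 applies to $X=x$ with $a=\sigma+\Delta$ and $b=v'$. With this $R$, we have $Y(t)=Z(\sigma+\Delta)e^{-t}+R(t)$. Put

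$$u_*=v'-\ell,\qquad y_*=yLe^{u-v'}.$$

Lemma 4 gives $Y(t)\asymp y_*e^{u_*-t}$ on $[t_0,u_*-C]$ and $Y\ge\mu^{1/3}$ on $[u_*+C,\tau]$. It also gives $Y(\tau)\ge\mu e^{-O(L^{3/4})}$, while boundedness of $f$ gives $Y(\tau)\lesssim\mu$.

Thus Lemma 5 applies again. At the two ends of the range of $v'$, we have $y_*\asymp\ell L^{1/2}$ and $y_*\asymp\ell L^{3/2}$. By (13), the coordinate $v''$ after the second cycle satisfies

$$v''=\tau+o(L)\ \text{ if }v'=u+\ell/2,\qquad v''=O(1)\ \text{ if }v'=u-\ell/2.\tag{20}$$

**The horseshoe.** Define

$$K_1=\{\varphi\in K_0:P\varphi\in\mathcal K\},\qquad K_2=\{\varphi\in K_0:|v'-u|\le\ell/2,\ P^2\varphi\in\mathcal K\}.$$

These sets are closed. They are disjoint because $u-\ell/2>\sigma+2\Delta$. Put $Q=P^j$ on $K_j$.

Call a path in $\mathcal K$ *crossing* if it joins the faces $v=\sigma\pm2\Delta$. Such paths exist: take $\log W$ equal to $0$ for $t\le0$, equal to $v$ for $t\ge\sigma$, and linear in between.

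By (16), every crossing path has a subpath in $K_0$ joining $y=\sqrt\ell$ to $y=L^2$. By (19), along this subpath $v'$ traverses both $[\sigma-2\Delta,\sigma+2\Delta]$ and $[u-\ell/2,u+\ell/2]$. By (20), while $v'$ traverses the second interval, $v''$ traverses the first.

Hence, for each $j\in\{1,2\}$, every crossing path has a subpath in $K_j$ whose image under $Q$ is crossing. By induction, every finite word is an itinerary.

For fixed $\mu$, the image of $Q$ is bounded and equi-Lipschitz, so it is relatively compact. A diagonal argument gives a two-sided orbit for every two-sided itinerary. The set $\Lambda$ of points on two-sided orbits is compact and invariant. Its forward itinerary map is continuous and onto $\{1,2\}^{\mathbb N}$. ∎

## 6. Consequences

**Proof of Corollary C.** In both constructions a cycle lasts less than $3\tau$. So the return time for symbol $j$ is at most $3\tau j$.

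Let $g=(1+\sqrt5)/2$. The Bernoulli measure with probabilities $g^{-1},g^{-2}$ has entropy $\mathbb E[j]\log g$. Lift it to an invariant measure on $\Lambda$. By Abramov's formula, the suspension of $Q|_\Lambda$ has entropy at least $(\log g)/(3\tau)$.

The natural map from this suspension into the phase space has fibres of bounded cardinality. Indeed, a segment determines its bounded entire solution, by analyticity [18]. Visits of that solution to $\Lambda$ are uniformly separated in time, because each corresponds to the end of an interval of fixed length on which $x$ decreases strictly to $1$.

Factor maps with finite fibres preserve topological entropy [20]. The variational principle then gives an ergodic measure of positive entropy. Such a measure gives zero mass to every equilibrium and periodic orbit. ∎

**Large populations of cells.** Finally, we return to the stochastic setting of [1], now with regulation and a maturation delay.

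Let each of $K$ stem cells start lineages at rate $\mu f(X_K(t))$, where $X_K=N/(KA_K)$ and $N$ counts mature cells. After time $\tau$, a lineage delivers an independent number of mature cells. This number has mean $A_K\ge1$ and second moment $O(K^\gamma A_K^2)$, with $0\le\gamma<1$, as for the near-critical progenitors of [1]. Mature cells die at rate $1$.

**Proposition 6.** Fix $\mu,\tau$ and any solution $x$ constructed above. Start with $X_K=x$ on $[-\tau,0)$ and $N(0)=\lfloor KA_Kx(0)\rfloor$. There is $c>0$ such that

$$\sup_{0\le t\le c\log K}|X_K(t)-x(t)|\to0\quad\text{in probability as }K\to\infty.$$

*Proof.* The process $X_K$ satisfies the integrated form of (1), up to a delayed production martingale and a death martingale. Since $f$ and $\mathbb EX_K(t)$ are bounded, Doob's inequality bounds their expected squared suprema on $[0,t]$ by $C(1+t)K^{\gamma-1}$. Since $f$ is Lipschitz, Gronwall's inequality gives

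$$\mathbb E\sup_{[0,t]}|X_K-x|^2\le Ce^{Ct}K^{\gamma-1}.$$

Take $c<(1-\gamma)/C$. ∎

So every prescribed finite itinerary occurs with probability tending to one from suitable initial conditions. In contrast with the unregulated model, the relative size of these fluctuations does not vanish as $K\to\infty$.
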